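\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathscr B}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Allard regularity for Legendrian varifolds]{Allard regularity for Hamiltonian stationary Legendrian varifolds in contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Allard type $\epsilon$-regularity theorem for Legendrian varifolds that are stationary only under contact Hamiltonian deformations. In a contact $5$-manifold, a rectifiable varifold of this kind with density at least one is smooth near every point of density close to one, and on an open dense subset of its support. In higher dimensions, $\epsilon$-regularity and dense regularity hold under a lower bound on volume ratios, and fail without it. We assume no minimizing property, no parametrization, and no control of the curvature or of the Lagrangian angle.
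\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\alpha,h)$ be a $(2n+1)$-dimensional manifold, $n\ge2$, with a contact form $\alpha$ and a smooth metric $h$ on $\xi=\ker\alpha$ that is compatible with $d\alpha$. An $n$-dimensional submanifold is Legendrian if it is tangent to $\xi$. It is Hamiltonian stationary if the first variation of its volume vanishes along all compactly supported contact vector fields. This is the contact version of a variational problem of Oh \cite{Oh}, and it makes sense for varifolds. A point in the support of a varifold $V$ is \emph{regular} if, near that point, $V$ is a constant multiple of a smooth embedded submanifold.

Minimal Legendrian submanifolds are examples, and so are the lifts of exact Hamiltonian stationary Lagrangians. Schoen and Wolfson \cite{SW} discovered that for $n=2$ these lifts satisfy a monotonicity formula, which the Lagrangians themselves lack. They also found singular cones. Rivi\`ere \cite{R} gave an explicit formula. Pigati and Rivi\`ere \cite{PR} extended it to all Hamiltonian stationary Legendrian $2$-varifolds, defined their density, and proved a closure theorem for the integral ones. For $n\ge3$, Orriols \cite[Appendix B]{Or} showed that monotonicity is false.

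The regularity theory of stationary varifolds starts from Allard's theorem \cite{Al1}. In the Hamiltonian stationary setting, the known regularity theorems require more than stationarity of a varifold. Those of \cite{SW} and \cite{Or} concern minimizers, among maps and among currents respectively. The theorem of \cite{PR} concerns varifolds that have a weakly conformal $W^{1,2}$ parametrization and remain stationary after localization in the domain. On the Lagrangian side, Bhattacharya, Chen and Warren \cite{BCW} treat $C^1$ submanifolds, and Bhattacharya, Orriols and Skorobogatova \cite{BOS} treat Lipschitz submanifolds with angle in $W^{1,2}$. Ding \cite{D} proves an Allard type theorem for currents with bounded, single-valued, harmonic phase in Ricci-flat K\"ahler manifolds. To our knowledge, a general integral varifold in the sense of \cite{PR} was not known to have a single regular point.

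\vspace{.2cm}

Our first result is Allard's theorem for this class. The density $\Theta_V$ is recalled in section \ref{sec surfaces}; it is that of \cite{PR}, normalized to be $1$ on a plane.

\begin{thm}\label{thm surfaces}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $n=2$, and let $V$ be a rectifiable Hamiltonian stationary Legendrian varifold in $(M,\alpha,h)$ with $\Theta_V\ge1$ almost everywhere. Then
\begin{itemize}
\item[(i)] every $p\in\spt V$ with $\Theta_V(p)<1+\epsilon_0$ is regular;
\item[(ii)] almost every point with $\Theta_V<2$ is regular;
\item[(iii)] the regular points form an open dense subset of $\spt V$.
\end{itemize}
\end{thm}

For general $n$, call $V$ \emph{noncollapsed} if every point has a neighborhood $U$ and a constant $\kappa>0$ such that each Carnot--Carath\'eodory ball in $U$ of small radius $r$, centered on $\spt V$, has mass at least $\kappa r^n$. This clearly holds near regular points.

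\begin{thm}\label{thm general}
Let $n\ge2$, and let $V$ be a noncollapsed rectifiable Hamiltonian stationary Legendrian varifold in $(M,\alpha,h)$ with multiplicity $\theta\ge1$ almost everywhere. Then
\begin{itemize}
\item[(i)] every $p\in\spt V$ at which some blow-up is a Legendrian plane with multiplicity less than $2$ is regular;
\item[(ii)] almost every point with $\theta<2$ is regular;
\item[(iii)] the regular points form an open dense subset of $\spt V$.
\end{itemize}
For each $n\ge3$, all three statements fail without the noncollapsing hypothesis, even if $\theta=1$.
\end{thm}

Both theorems rest on a quantitative $\epsilon$-regularity theorem (Theorem \ref{thm eps}), which holds up to the optimal mass ratio $2$. Like Allard's theorem, they do not give almost everywhere regularity at higher multiplicity. They also have a consequence for smooth Lagrangian surfaces, with no bound on curvature or genus.

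\begin{cor}\label{cor lag}
In a symplectic $4$-manifold with a compatible metric, let $L_k$ be properly immersed Hamiltonian stationary Lagrangian surfaces that converge as varifolds to a smooth properly embedded Lagrangian surface $L$ with multiplicity one. If all $L_k$ are exact in a fixed Darboux ball around $p\in L$, then near $p$ the $L_k$ are eventually single graphs and converge smoothly to $L$.
\end{cor}

We follow the scheme of Chen and Ma \cite{CM}, which builds on \cite{CW}, \cite{JLS} and \cite{BCW}. One works in Darboux balls in which the rescaled metric is almost flat, and shows that smallness of a scale invariant quantity forces a graph whose potential solves a fourth order elliptic equation. In \cite{CM} that quantity is the $L^n$ norm of the second fundamental form. We use the $L^2$ distance to a Legendrian plane instead, and prove its decay by biharmonic approximation, as is done for minimizers in \cite{SW} and \cite{Or}. A lower mass bound was used in place of monotonicity in Allard's theorem for anisotropic integrands \cite{Al2}.

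The difficulty is that the full first variation of $V$ is not known to be a measure, and there are no competitors. So the usual Lipschitz approximation is unavailable, and for $n\ge3$ the mass ratio may drift from one scale to the next. We deal with this in three steps. First, Hamiltonians that are polynomial in the normal variables recover the missing tangential variations, up to an error bounded by the tilt (Lemma \ref{lem transport}). Second, if the excess is $\epsilon^2$, it suffices to keep $V$ single sheeted through $O(\log(1/\epsilon))$ dyadic scales, and over so few scales the drift is negligible (Proposition \ref{prop blowup}). Third, we run the argument below twice the least multiplicity of a limit plane, and deduce only at the end that this multiplicity is $1$.

\vspace{.2cm}

Section \ref{sec background} contains the definitions and the coordinates. In section \ref{sec estimates} we collect the estimates that come from Hamiltonian test functions, and in section \ref{sec eps} we prove $\epsilon$-regularity. Theorem \ref{thm general} is proved in section \ref{sec general}. Theorem \ref{thm surfaces} and Corollary \ref{cor lag} are proved in section \ref{sec surfaces}.

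We write $B_r(a)$ for open balls in $\R^n$, $B_r=B_r(0)$ and $\omega_n=|B_1|$. Matrices carry the Hilbert--Schmidt norm, and repeated indices are summed. We set $\gamma=1/(n+4)$. We also fix $\varphi(x)=\varphi_0(|x|)\in C_c^\infty(B_1)$ that is nonnegative, constant near $0$, positive on $\overline{B_{1/2}}$ and of integral one, and we put $\varphi_r=r^{-n}\varphi(\cdot/r)$ for $r>0$.

\section{Background}\label{sec background}

\subsection{Hamiltonian stationary Legendrian varifolds}
A \emph{Legendrian varifold} in an open set $U\subset M$ is a Radon measure $V$ on the bundle of pairs $(p,T)$, where $p\in U$ and $T$ is a Lagrangian subspace of $(\xi_p,d\alpha)$. Its projection to $U$ is denoted by $\mu$, and $\spt V=\spt\mu$. Rectifiability and the multiplicity $\theta$ are meant in the usual sense \cite{Si}, for any Riemannian extension of $h$. The multiplicity one varifold of a submanifold $L$ is $|L|$.

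For a smooth function $f$, let $W_f$ be the contact vector field with $\alpha(W_f)=f$. Its flow preserves $\xi$, so we may define
\[
\cD_hf(p,T)=\tfrac12(\mathcal L_{W_f}h)(e_i,e_i),
\]
where $e_1,\dots,e_n$ is an $h$-orthonormal basis of $T$.

\begin{dfn}
$V$ is Hamiltonian stationary in $U$ if $\int\cD_hf\,dV=0$ for all $f\in C_c^\infty(U)$.
\end{dfn}

\subsection{Darboux coordinates and rescaling}
By Darboux's theorem we may work in open subsets of $\mathbb H=\R^n_x\times\R^n_y\times\R_z$ with $\alpha=dz-y\cdot dx$. The group law
\[
(a,b,c)\cdot(x,y,z)=(a+x,\ b+y,\ c+z+b\cdot x)
\]
makes $\alpha$ and the frame $X_i=\partial_{x_i}+y_i\partial_z$, $Y_i=\partial_{y_i}$ of $\xi$ left invariant. In this frame $h$ is a positive symmetric symplectic matrix. Put
\[
\nabla f=(Xf,Yf),\quad J(a,b)=(-b,a),\quad [h]_U=\sup_U\big(|h-I|+|\nabla h|+|\partial_zh|\big).
\]
Then $W_f=J\nabla f+f\partial_z$. For a function $u$ of $x$ let $\Gamma(u)=\{(x,Du(x),u(x))\}$, and let $P_0=\Gamma(0)$.

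We identify a plane $T\subset\R^{2n}$ with the Euclidean orthogonal projection onto it, and we also write $P_0$ for the direction of $P_0$. Since $T$ is Lagrangian, $JT+TJ=J$. Hence
\[
T=\begin{pmatrix}I-R&S\\ S&R\end{pmatrix},\qquad S,R\text{ symmetric},\qquad |T-P_0|^2=2\tr R.
\]
Let $\mathsf B_f$ be the matrix of horizontal derivatives of $J\nabla f$, and let $T_h$ be the $h$-orthogonal projection onto $T$. Then
\[
\cD_hf=\tr(\mathsf B_fT_h)+\tfrac12(W_fh)(e_i,e_i).
\]
For $h=I$ we write $\cD f$, and this formula becomes
\begin{equation}\label{flat div}
\cD f=-X_iY_if+S_{ij}(X_iX_j-Y_iY_j)f+R_{ij}(X_iY_j+Y_jX_i)f.
\end{equation}
Since $T_h-T=T(T_h-T)$, we have for $[h]_U\le1/2$
\begin{equation}\label{metric error}
|\cD_hf-\cD f|\le C[h]_U\big(|f|+|\nabla f|+|\mathsf B_fT|\big)\quad\text{in }U.
\end{equation}

Let $\zeta=(x,y)$, $t=x\cdot y-2z$ and $\|p\|=(|\zeta|^4+4t^2)^{1/4}$. The Kor\'anyi distance $d(p,q)=\|p^{-1}q\|$ is locally comparable to the Carnot--Carath\'eodory distance of $h$. We denote its balls by $\cB_r(q)$, with $\cB_r=\cB_r(0)$. We also use the boxes
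\[
\cC_r=\{|x|<r,\ |y|<r,\ |z|<r^2\},\qquad \cB_r\subset\cC_r\subset\cB_{3r}.
\]

A symplectic matrix $A$ acts on $\mathbb H$ by $(\zeta,t)\mapsto(A\zeta,t)$, and $\delta_r(\zeta,t)=(r\zeta,r^2t)$. These are group automorphisms that preserve $\xi$. A \emph{frame} with center $q$ and radius $r$ is a map $\Upsilon(p)=q\cdot A\delta_rp$. It is a \emph{rigid motion} if $r=1$ and $A$ is unitary. The pull-back of $(V,h)$ is
\[
V^\Upsilon=r^{-n}(\Upsilon^{-1})_*V,\qquad h^\Upsilon=r^{-2}\Upsilon^*h=A^{\top}(h\circ\Upsilon)A,
\]
where $V$ is pushed forward as a measure. This preserves Hamiltonian stationarity, rectifiability and multiplicity.

We call $\Upsilon$ \emph{adapted} if $h^\Upsilon(0)=I$; one such choice is $A=h(q)^{-1/2}$. As in \cite{JLS} and \cite{CM}, the \emph{Darboux ball} $\sB_r(q)=\Upsilon(\cB_1)$ is the same for all adapted frames with center $q$ and radius $r$. If $[h]_U\le1/2$ and $q\in U$, then $\cB_{r/2}(q)\subset\sB_r(q)\subset\cB_{2r}(q)$. If moreover $\Upsilon$ is adapted, $r\le1$ and $\Upsilon(\cB_\rho)\subset U$, then
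\begin{equation}\label{metric decay}
[h^\Upsilon]_{\cB_\rho}\le C(n,\rho)\,r\,[h]_U.
\end{equation}
A \emph{blow-up} of $V$ at $q$ is a limit of pull-backs by adapted frames with center $q$ and radii tending to $0$.

A \emph{Legendrian plane} is a set $P=\Psi(P_0)$ with $\Psi$ a rigid motion. We write $\vec P$ for its direction and put $(y_P,z_P)=(y,z)\circ\Psi^{-1}$. A frame of radius $1$ that preserves $P_0$ is a translation in $x$ composed with a map
\[
(x,y,z)\mapsto\big(G(x+Ny),\ G^{-\top}y,\ z+\tfrac12Ny\cdot y\big),\qquad N=N^\top.
\]
So $|y_P|$ and $z_P$ depend only on $P$. More generally, let $\Psi_1,\Psi_2$ be frames of radius $1$ with $\Psi_1(P_0)=\Psi_2(P_0)$, and let $(y^{(i)},z^{(i)})=(y,z)\circ\Psi_i^{-1}$. Then
\begin{equation}\label{compare}
|y^{(1)}|\le C|y^{(2)}|,\qquad |z^{(1)}-z^{(2)}|\le C|y^{(2)}|^2,
\end{equation}
where $C$ depends only on bounds for the two matrices. If $P=\Gamma(Q)$ for a quadratic polynomial $Q$, one such pair of functions is $(y-DQ(x),z-Q(x))$.

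\subsection{Convergence of noncollapsed varifolds}\label{subsec conv}
Fix $0<\kappa\le\omega_n$.

\begin{dfn}
For $U\subset\mathbb H$ open, $\cV_\kappa(U)$ is the set of pairs $(V,h)$ such that $V$ is a rectifiable Legendrian varifold in $U$, Hamiltonian stationary for $h$, with $\theta\ge1$ almost everywhere, and such that $\mu(\sB_r(q))\ge\kappa r^n$ whenever $q\in\spt V$ and $\sB_r(q)\subset U$.
\end{dfn}

Pull-back by a frame preserves this class, with the same $\kappa$. If $[h]_U\le1/2$, then
\begin{equation}\label{lower}
\mu(\cB_r(q))\ge2^{-n}\kappa r^n\quad\text{for }q\in\spt V,\ \cB_r(q)\subset U.
\end{equation}
Suppose that $(V_k,h_k)\in\cV_\kappa(U)$ have locally bounded masses and $[h_k]_U\to0$. A subsequence converges as measures to some $V_\infty$, which we call a \emph{limit varifold}. It is Hamiltonian stationary for $I$ and satisfies \eqref{lower}. By \eqref{lower}, its support is exactly the set of limit points in $U$ of sequences $p_k\in\spt V_k$. We define
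\[
m_*=\inf\{m>0:\ m|P_0|\text{ is a limit varifold in some neighborhood of }0\}.
\]
This number depends only on $n$ and $\kappa$, and $0<m_*\le1$. We will show that $m_*=1$; for $n=2$, compare the closure theorem of \cite{PR}.

Finally, suppose that a varifold is Hamiltonian stationary for $I$, and that $T=P_0$ and $y=0$ almost everywhere. Applying \eqref{flat div} to $y_if$, we see that its weight satisfies
\begin{equation}\label{invariance}
\int X_if\,d\mu=0\quad\text{for all }f\in C_c^\infty(U)\text{ and all }i.
\end{equation}

\section{Estimates from Hamiltonian test functions}\label{sec estimates}

We begin with a height bound and a Caccioppoli inequality.

\begin{lem}\label{lem height}
Let $K\subset U$ be compact. Let $(V,h)\in\cV_\kappa(U)$ satisfy $\mu(U)\le\Lambda$ and
\[
\int_U(|y|^2+z^2)\,d\mu+[h]_U^2\le\epsilon^2.
\]
If $\epsilon$ is small, then
\[
|y|+|z|\le C\epsilon^{2\gamma}\ \text{ on }K\cap\spt V,\qquad\int_K|T-P_0|^2\,dV\le C\epsilon^2.
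\]
The constants depend only on $n,\kappa,\Lambda,K,U$. If $U\cap P_0$ is connected, then any sequence of such varifolds with $\epsilon\to0$ subconverges to $m|P_0|$ for a constant $m\ge0$.
\end{lem}

\begin{proof}
Let $p\in\spt V$ and $\cB_\rho(p)\subset U$ with $\rho\le1$. Put $a=\max\{|y(p)|,|z(p)|^{1/2}\}$. On $\cB_{a/4}(p)$ we have $|y-y(p)|\le a/4$ and $|z-z(p)|\le a^2/2$. So either $|y|\ge a/2$ or $|z|\ge a^2/2$ throughout this ball. By \eqref{lower},
\begin{equation}\label{point height}
\min\{a,\rho\}^{n+4}\le C(n,\kappa)\int_U(|y|^2+z^2)\,d\mu.
\end{equation}
This gives the first estimate.

Choose $\eta\in C_c^\infty(U\cap P_0)$ equal to $1$ near $K\cap P_0$, and $\delta>0$ such that
\[
K'=\{x\in\spt\eta,\ |y|+|z|\le\delta\}\subset U.
\]
By the first estimate on $K'$, the function $f=\eta(x)^4z$ can be cut off in $(y,z)$ inside $K'$ without changing it near $K'\cap\spt V$. With $\psi=\eta^4$, formula \eqref{flat div} gives
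\[
\cD f=\tfrac12\psi|T-P_0|^2+S_{ij}(\psi_{ij}z+2\psi_iy_j).
\]
Also $|f|+|\nabla f|+|\mathsf B_fT|\le C(\psi|T-P_0|+|y|+|z|)$. By stationarity and \eqref{metric error},
\[
\int_{K'}\eta^4|T-P_0|^2dV\le C\int_{K'}\Big(\eta^2|T-P_0|\,(|y|+|z|+\epsilon)+\epsilon(|y|+|z|)\Big)dV.
\]
The second estimate follows from the Cauchy--Schwarz inequality. A limit as $\epsilon\to0$ is supported on $P_0$ and has $T=P_0$, so the last statement follows from \eqref{invariance}.
\end{proof}

The leading term of \eqref{flat div} only involves the combination $X_iY_if$. The next lemma shows that this suffices to control each $X_i$ separately.

\begin{lem}\label{lem transport}
Let $V$ be Hamiltonian stationary in $\cC_1$ with finite mass, and let $\lambda=[h]_{\cC_1}\le1/2$. Assume that $|y|,|z|\le1/2$ on $\spt V$. If $g$ is a polynomial in $(y,z)$ with coefficients in $C_c^\infty(B_1)$, then for each $i$
\[
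\Big|\int X_ig\,d\mu\Big|\le C(g)\int\big(|T-P_0|+\lambda\big)\,dV.
\]
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of such polynomials. Every $f\in\mathcal P$ is an admissible test function after a cut-off away from $\spt V$. By \eqref{flat div} and \eqref{metric error}, the integral of $X_jY_jf$ satisfies the asserted bound. So it suffices to show that $X_ig\equiv0$, where $\equiv$ means equality modulo $\{X_jY_jf:f\in\mathcal P\}$.

Let $\psi\in C_c^\infty(B_1)$, let $G$ be a polynomial in $z$, and let $\beta$ be a multi-index of length $k$. We claim that
\begin{equation}\label{algebra}
\psi\,G^{(k)}y^\beta\equiv(-1)^k(\partial^\beta\psi)\,G.
\end{equation}
This is trivial for $k=0$. For $k\ge1$ take $f=\psi G^{(k-1)}y^\beta$. Then
\[
X_jY_jf=k\,\psi\,G^{(k)}y^\beta+\sum_j\beta_j\,\psi_j\,G^{(k-1)}y^{\beta-e_j}.
\]
By induction the last sum is $\equiv k(-1)^{k-1}(\partial^\beta\psi)G$, which proves \eqref{algebra}.

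The functions $g=\psi G^{(k)}y^\beta$ span $\mathcal P$, and
\[
X_ig=\psi_i\,G^{(k)}y^\beta+\psi\,G^{(k+1)}y^{\beta+e_i}.
\]
By \eqref{algebra} these two terms are equivalent to $(-1)^k(\partial^{\beta+e_i}\psi)G$ and to its negative.
\end{proof}

\begin{lem}\label{lem leaves}
Let $V_\infty$ be a limit varifold that has $T=P_0$ almost everywhere and satisfies \eqref{invariance}. Then near each point of its support, $V_\infty=m|\Gamma(\ell)|$ for an affine function $\ell$ and a constant $m\ge m_*$.
\end{lem}

\begin{proof}
Put $\hat z=z-x\cdot y$. In the coordinates $(x,y,\hat z)$ we have $X_i=\partial_{x_i}$, so locally $\mu_\infty=dx\otimes\nu$ for a measure $\nu$ in the variables $(y,\hat z)$. Letting $r\to0$ in \eqref{lower}, we see that every point of $\spt\nu$ is an atom of mass at least $2^{-n}\kappa/\omega_n$. Thus these points are isolated. Each corresponds to a plane $\Gamma(\ell)$, which is a left translate of $P_0$. Its multiplicity is at least $m_*$ by definition.
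\end{proof}

The two lemmas show that a single sheet cannot split when the scale is halved.

\begin{lem}\label{lem persistence}
Given $\tau,\Lambda>0$, there is $\delta=\delta(n,\kappa,\tau,\Lambda)>0$ with the following property. Let $(V,h)\in\cV_\kappa(\cC_1)$ with $|y|,|z|\le1/2$ on $\spt V$, and assume
\[
\mu(\cC_1)\le\Lambda,\qquad\int\varphi(x)\,d\mu\le2m_*-\tau,\qquad[h]_{\cC_1}+\int|T-P_0|\,dV\le\delta.
\]
Then there is an affine function $\ell$ such that $|y-D\ell|\le1/4$ and $|z-\ell(x)|\le1/8$ on $\spt V\cap\{|x|\le1/2\}$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $\delta\to0$ that converge to $V_\infty$. Then $T=P_0$ almost everywhere for $V_\infty$. Lemma \ref{lem transport} gives
\[
\int\psi_i(x)\,G(y,\hat z)\,d\mu_\infty=0
\]
for all $\psi\in C_c^\infty(B_1)$ and all polynomials $G$, and hence for all continuous $G$. Therefore $\mu_\infty=dx\otimes\nu$ over all of $B_1$, and $\nu$ has total mass at most $2m_*-\tau$. By Lemma \ref{lem leaves}, $\spt\nu$ has at most one point. So $\spt V_\infty$ lies in one plane $\Gamma(\ell)$. The convergence of the supports now gives a contradiction.
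\end{proof}

The last lemma of this section will be applied once the support is known to lie in a graph. Its proof is a commutator estimate in the manner of \cite{CET}, and needs a H\"older exponent greater than $1/2$.

\begin{lem}\label{lem graph}
Let $V$ be Hamiltonian stationary in $\cC_\rho$. Suppose that for $V$-almost every $(p,T)$ we have $p\in\Gamma(u)$ and $T=T_p\Gamma(u)$, where $\|u\|_{C^{2,3/4}(B_\rho)}+[h]_{\cC_\rho}$ is small in terms of $n$ and $\rho$. Then $V=\theta|\Gamma(u)|$ for a constant $\theta$. If $\theta\ne0$, then $u$ is smooth, with interior bounds on all derivatives that depend only on $n$, $\rho$ and bounds for the derivatives of $h$.
\end{lem}

\begin{proof}
Let $u_\delta=u*\varphi_\delta$. Since $\varphi$ is even, on compact subsets of $B_\rho$ we have
\begin{gather*}
|u-u_\delta|+|Du-Du_\delta|\le C\delta^{7/4},\qquad|D^2u-D^2u_\delta|\le C\delta^{3/4},\\
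|D^{2+i}u_\delta|\le C\delta^{3/4-i}\qquad(i=1,2).
\end{gather*}
Let $\sqrt g\,dx$ and $\sqrt{g_\delta}\,dx$ be the volume elements of $\Gamma(u)$ and $\Gamma(u_\delta)$. For $\psi\in C_c^\infty(B_\rho;\R^n)$ put
\[
\eta=\psi/\sqrt{g_\delta},\qquad f=\eta(x)\cdot(Du_\delta(x)-y).
\]
Then $|D^i\eta|\le C\delta^{3/4-i}$ for $i=1,2$. Since $f$ vanishes on $\Gamma(u_\delta)$, the field $W_f$ is tangent to this graph, and its $x$-component is $\eta$. So on the tangent planes of $\Gamma(u_\delta)$, the function $\cD_hf$ is the intrinsic divergence $\dv\psi/\sqrt{g_\delta}$.

Compare the points of $\Gamma(u)$ and $\Gamma(u_\delta)$ over the same $x$. At both, $f$, $\nabla f$ and $\mathsf B_f$ are $O(\delta^{-1/4})$. Their values at the two points differ by at most $C\|\eta\|_{C^2}|Du-Du_\delta|\le C\delta^{1/2}$. The coefficients of $\cD_h$ are smooth in $(p,T)$, so they differ by $O(\delta^{3/4})$. Therefore
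\[
\cD_hf=\dv\psi/\sqrt{g_\delta}+O(\delta^{1/2})\qquad V\text{-almost everywhere}.
\]
We integrate and let $\delta\to0$ to get $\int(\dv\psi/\sqrt g)\,d\mu=0$. Hence the projection of $\mu$ to $B_\rho$ is $\theta\sqrt g\,dx$ with $\theta$ constant.

Let $\theta\ne0$. The Hamiltonians that depend only on $x$ show that $u$ is a critical point of $\int F(x,u,Du,D^2u)\,dx$, where $F=\sqrt g$. For $h=I$ we have $F=\det(I+(D^2u)^2)^{1/2}$. So under our smallness assumption $F$ is uniformly convex in $D^2u$, and the bootstrap argument of \cite{BCW} and \cite[Section 3]{CM} applies. Indeed, the difference quotients $w$ of $u$ solve uniformly elliptic equations
\[
\sum_{|\beta|,|\beta'|\le2}\partial^\beta(a_{\beta\beta'}\partial^{\beta'}w)=\sum_{|\beta|\le2}\partial^\beta b_\beta
\]
with $a$ and $b$ bounded in $C^{0,3/4}$. The interior Schauder estimate \cite[\S9]{ADN} bounds $w$ in $C^{2,3/4}$ by $C(\|w\|_{C^0}+\|b\|_{C^{0,3/4}})$. So $u\in C^{3,3/4}_{loc}$. We then differentiate the equation and repeat.
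\end{proof}

\section{Excess decay and $\epsilon$-regularity}\label{sec eps}

\subsection{Biharmonic approximation}
The following proposition is the main step of the paper.

\begin{prop}\label{prop blowup}
Let $(V_k,h_k)\in\cV_\kappa(\cC_4)$ have bounded masses, and let $V_k\to m|P_0|$ with $0<m<2m_*$. Assume that
\[
\int(|y|^2+z^2)\,d\mu_k\le\epsilon_k^2\to0,\qquad\lambda_k:=[h_k]_{\cC_4}=o(\epsilon_k).
\]
Then there is a biharmonic function $v$ on $B_3$ with $m\int v^2\le1$ such that, along a subsequence,
\[
\int_{\cC_1}\big(|y-\epsilon_kDv(x)|^2+|z-\epsilon_kv(x)|^2\big)\,d\mu_k=o(\epsilon_k^2).
\]
\end{prop}

\begin{proof}
We take $k$ large and drop it from the notation. Constants do not depend on $k$. By Lemma \ref{lem height},
\begin{equation}\label{basic bounds}
|y|+|z|\le C\epsilon^{2\gamma}\ \text{ on }\cC_3\cap\spt V,\qquad\int_{\cC_3}|T-P_0|^2\,dV\le C\epsilon^2.
\end{equation}
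We restrict $V$ to $\cC_3$. Test functions then need compact support only in $x$.

\emph{Step 1: the limit equation.} By the Cauchy--Schwarz inequality, the projections to $B_3$ of the measures $\epsilon^{-1}z\mu$ and $\epsilon^{-1}y\mu$ subconverge to $mv\,dx$ and $mw\,dx$, where $v,w\in L^2$ and $m\int v^2\le1$. For $\psi\in C_c^\infty(B_3)$, formula \eqref{flat div} gives
\begin{align*}
\cD(\psi zy_j)&=-z\psi_j-y_j\psi+O\big((|y|+|z|)|T-P_0|\big),\\
\cD(\psi+\tfrac12\psi_{ij}y_iy_j)&=-y\cdot D\Delta\psi+O\big(|y|\,|T-P_0|\big).
\end{align*}
The integrals of the left sides are $O(\lambda)$ by \eqref{metric error}, and those of the remainders are $O(\epsilon^2)$. We divide by $\epsilon$ and pass to the limit. This gives $w=Dv$ and $\Delta^2v=0$, so $v$ is smooth.

\emph{Step 2: comparison of two consecutive scales.} For $a\in B_1$ and $r\le1$ define
\begin{align*}
Z(a,r)&=\spt V\cap\{|x-a|<r\},\\
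E(a,r)&=r^{-n}\int_{Z(a,r)}|T-P_0|^2\,dV,\\
m(a,r)&=\int\varphi_r(x-a)\,d\mu.
\end{align*}
Let $G_a=(y,\ z-(x-a)\cdot y)$. When $m(a,r)>0$, let $b(a,r)\in\R^{n+1}$ be the mean of $G_a$ for the measure $\varphi_r(x-a)\mu$.

Fix $\Lambda$ larger than the masses of the $V_k$ and than $2^{n+1}/\min_{\overline{B_{1/2}}}\varphi$. Call $(a,r)$ \emph{confined} if $\mu(Z(a,r))\le\Lambda r^n$ and there is an affine function $\ell$ with
\[
|y-D\ell|\le r/2,\qquad|z-\ell(x)|\le r^2/2\qquad\text{on }Z(a,r).
\]
If $Z(a,r)$ is empty we take $\ell=0$. For a confined pair, consider the frame
\[
\Upsilon(x,y,z)=\big(a+rx,\ D\ell+ry,\ \ell(a+rx)+r^2z\big).
\]
By \eqref{basic bounds} it maps $\cC_1$ into $\cC_3$. The pull-back satisfies the hypotheses of Lemma \ref{lem transport} with $[h^\Upsilon]_{\cC_1}\le\lambda$, and
\[
G_a\circ\Upsilon=(D\ell,\ell(a))+(ry,r^2\hat z).
\]
Write $\varphi-\varphi_{1/2}=\dv\eta$ with $\eta\in C_c^\infty(B_1;\R^n)$. The functions $g=1,y_j,\hat z$ satisfy $X_ig=0$, so $(\varphi-\varphi_{1/2})g=X_i(\eta^ig)$. Lemma \ref{lem transport} therefore gives
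\begin{equation}\label{drift}
|m(a,r)-m(a,r/2)|\le C\big(E(a,r)^{1/2}+\lambda\big).
\end{equation}
If $m(a,r)$ and $m(a,r/2)$ are at least $m/2$, it also gives
\begin{equation}\label{b drift}
|b(a,r)-b(a,r/2)|\le Cr\big(E(a,r)^{1/2}+\lambda\big).
\end{equation}
Moreover, $|G_a-b(a,r)|\le Cr$ on $Z(a,r)$ whenever $m(a,r)>0$.

\emph{Step 3: logarithmically many scales.} Let $r_j=2^{-j}$, and choose $N$ with $r_N\le\epsilon^2<r_{N-1}$. For $a\in B_1$, let $j(a)$ be the least $j\ge0$ such that $j=N$ or $E(a,r_j)>\epsilon^{2\gamma}$. We claim that for $j\le j(a)$
\begin{equation}\label{induction}
(a,r_j)\text{ is confined},\qquad|m(a,r_j)-m(a,1)|\le Cj\epsilon^\gamma.
\end{equation}
Note that $m(a,1)\to m$ uniformly in $a$, and that $N\epsilon^\gamma\to0$. So \eqref{induction} implies
\[
m/2\le m(a,r_j)\le2m_*-\tau,\qquad\tau:=m_*-m/2>0.
\]

For $j=0$ the claim follows from \eqref{basic bounds}. Assume it for some $j<j(a)$, so that $E(a,r_j)\le\epsilon^{2\gamma}$. The bound on $m(a,r_{j+1})$ follows from \eqref{drift}. Lemma \ref{lem persistence}, applied to the pull-back, provides the affine function at scale $r_{j+1}$. Finally, $m(a,r_j)\le2$ and the choice of $\Lambda$ give $\mu(Z(a,r_{j+1}))\le\Lambda r_{j+1}^n$. This proves the claim.

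\emph{Step 4: strong convergence.} Split $\cC_1\cap\spt V$ into the set $\mathcal G$ where $j(x)=N$ and the set $\mathcal F$ where $j(x)<N$. If $j(a)<N$ and $r=r_{j(a)}$, then
\[
r^n\le\epsilon^{-2\gamma}\int_{Z(a,r)}|T-P_0|^2\,dV.
\]
In particular $j(a)\ge3$, so $\mu(Z(a,8r))\le Cr^n$ by \eqref{induction}. Vitali's covering lemma and \eqref{basic bounds} give $\mu(\mathcal F)\le C\epsilon^{2-2\gamma}$. The integrand in the proposition is at most $C\epsilon^{4\gamma}$. Hence $\mathcal F$ contributes at most $C\epsilon^{2+2\gamma}=o(\epsilon^2)$.

At a point $p=(a,y,z)\in\mathcal G$ we have $G_a(p)=(y,z)$. For fixed $i\ge1$, summing \eqref{b drift} gives
\[
|(y,z)-b(a,r_i)|\le C\epsilon^2+C\sum_{j=i}^{N-1}r_j\big(E(a,r_j)^{1/2}+\lambda\big).
\]
Let $1\le j\le N$. If the part of $\mathcal G$ over a ball of radius $r_j$ is not empty, it lies in some $Z(a',r_{j-1})$ with $j(a')=N$. Its measure is then at most $Cr_j^n$. By Fubini's theorem and \eqref{basic bounds}, $\int_{\mathcal G}E(x,r_j)\,d\mu\le C\epsilon^2$. Minkowski's inequality now yields
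\[
\|(y,z)-b(x,r_i)\|_{L^2(\mathcal G,\mu)}\le C\epsilon^2+Cr_i\epsilon.
\]
By Step 1, as $k\to\infty$ the function $\epsilon^{-1}b(a,r_i)$ converges uniformly on $B_1$ to
\[
\int\varphi_{r_i}(x-a)\big(Dv,\ v-(x-a)\cdot Dv\big)\,dx=(Dv(a),v(a))+O(r_i).
\]
We conclude by letting first $k\to\infty$ and then $i\to\infty$.
\end{proof}

\subsection{Decay of the excess}
For a Legendrian plane $P$ and $r\le1$ define the scale invariant quantities
\[
H(r,P)=r^{-n}\int_{\cB_{16r}}\Big(\frac{|y_P|^2}{r^2}+\frac{z_P^2}{r^4}\Big)d\mu,\qquad\mathbf m(r)=r^{-n}\int\varphi_0\Big(\frac{\|p\|}r\Big)d\mu.
\]

\begin{prop}\label{prop decay}
There are $\vartheta=\vartheta(n)\in(0,1/20)$ and $C=C(n,\kappa)$, and for each $\tau>0$ there is $\epsilon_1=\epsilon_1(n,\kappa,\tau)>0$, with the following property. Let $(V,h)\in\cV_\kappa(\cB_{16})$, $0\in\spt V$ and $0<\epsilon\le\epsilon_1$. Assume
\begin{gather*}
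\mu(\cB_{16})\le2\omega_n16^n,\qquad\mathbf m(1)\le2m_*-\tau,\\
H(1,P)\le\epsilon^2,\qquad[h]_{\cB_{16}}\le\epsilon_1\epsilon.
\end{gather*}
Then there is a Legendrian plane $P'$ such that
\begin{gather*}
\mu(\cB_{16\vartheta})\le2\omega_n(16\vartheta)^n,\qquad|\mathbf m(\vartheta)-\mathbf m(1)|\le\epsilon^\gamma,\\
H(\vartheta,P')\le\vartheta^{3/2}\epsilon^2,\qquad|\vec P'-\vec P|\le C\epsilon.
\end{gather*}
\end{prop}

\begin{proof}
Consider a sequence that satisfies the hypotheses with $\epsilon_1\to0$. It suffices to prove the conclusions along a subsequence. After rigid motions, $P=P_0$ and the center of the balls is a point $q_k$ with $x(q_k)=0$. By \eqref{point height}, $\|q_k\|\le C\epsilon_k^{2\gamma}$, so the domains contain $\cC_4$. By Lemma \ref{lem height} we may assume that $V_k\to m|P_0|$ in $\cC_4$. Here $m>0$ because $q_k\in\spt V_k$, and hence $m_*\le m=\lim\mathbf m_k(1)\le2m_*-\tau$. Since $m<2$, the first conclusion holds for large $k$.

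For $r=1$ and $r=\vartheta$, estimate \eqref{basic bounds} gives
\[
\varphi_0(\|q_k^{-1}p\|/r)=\varphi(x/r)+O(\epsilon_k^{2\gamma})\quad\text{on }\cC_3\cap\spt V_k.
\]
Since $\varphi-\varphi_\vartheta$ is the divergence of a field supported in $B_1$, Lemma \ref{lem transport} gives $\int_{\cC_1}(\varphi-\varphi_\vartheta)\,d\mu_k=O(\epsilon_k)$. The second conclusion follows.

Let $v$ be given by Proposition \ref{prop blowup}. By interior estimates for biharmonic functions, $m\|v\|^2_{C^3(B_1)}\le C(n)$. Let $Q$ be the second order Taylor polynomial of $v$ at $0$, and put $P_k'=\Gamma(\epsilon_kQ)$. Then the fourth conclusion holds. For large $k$ we have $\cB_{16\vartheta}(q_k)\subset\cC_{17\vartheta}$, and $|y-\epsilon_kDQ|\le\vartheta$ on $\cC_1\cap\spt V_k$. So \eqref{compare} and Proposition \ref{prop blowup} give
\begin{align*}
\limsup_{k\to\infty}\frac{H_k(\vartheta,P_k')}{\epsilon_k^2}
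&\le\frac{C(n)m}{\vartheta^n}\int_{B_{17\vartheta}}\Big(\frac{|Dv-DQ|^2}{\vartheta^2}+\frac{|v-Q|^2}{\vartheta^4}\Big)dx\\
&\le C(n)\vartheta^2.
\end{align*}
We fix $\vartheta$ so small that the right side is less than $\vartheta^{3/2}$.
\end{proof}

\subsection{The $\epsilon$-regularity theorem}

\begin{thm}\label{thm eps}
For $\kappa\in(0,\omega_n]$ and $\tau>0$ there are $\epsilon_2,C>0$, depending only on $n,\kappa,\tau$, with the following property. Let $(V,h)\in\cV_\kappa(\cB_1)$, $0\in\spt V$ and $0<\epsilon\le\epsilon_2$. Assume
\[
\mu(\cB_1)\le(2-\tau)\omega_n,\qquad\int_{\cB_1}(|y|^2+z^2)\,d\mu+[h]_{\cB_1}^2\le\epsilon^2.
\]
Then $V=\theta|\Gamma(u)|$ in $\cC_{1/6}$, where $\theta$ is constant, $u$ is smooth, and
\[
\|u\|_{C^{2,3/4}(B_{1/6})}\le C\epsilon.
\]
The higher derivatives of $u$ obey the interior bounds of Lemma \ref{lem graph}. Moreover, $m_*=1$.
\end{thm}

Two Legendrian planes through $0$ at a small angle show that $2-\tau$ cannot be replaced by $2$.

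\begin{proof}
In Steps 1 and 2 we assume the stronger bound $\mu(\cB_1)\le(2m_*-\tau)\omega_n$. Put $K=\overline{\cB_{1/2}}\cap\spt V$.

\emph{Step 1: iteration.} For $q\in K$, let $\Upsilon$ be the adapted frame with center $q$, radius $1/64$ and matrix $h(q)^{-1/2}=I+O(\epsilon)$. It maps $\cB_{16}$ into $\cB_{5/6}$. By Lemma \ref{lem height}, any sequence of our varifolds with $\epsilon\to0$ subconverges to $m|P_0|$ with $m\le2m_*-\tau$. So if $\epsilon_2$ is small, then for every $q\in K$ the pull-back satisfies
\[
\mu^\Upsilon(\cB_{16})\le2\omega_n16^n,\qquad\mathbf m(1)\le2m_*-\tau/2.
\]
By \eqref{compare} it also satisfies $H(1,\Upsilon^{-1}P_0)\le C\epsilon^2$. By \eqref{metric decay}, its metric rescaled to radius $\vartheta^j$ has $[\,\cdot\,]_{\cB_{16}}\le C\epsilon\vartheta^j$.

We now apply Proposition \ref{prop decay} successively at the radii $\vartheta^j$, with $\tau/4$ in place of $\tau$ and $C'\epsilon\vartheta^{3j/4}$ in place of $\epsilon$. Here $C'=C'(n,\kappa,\tau)$ is large, and $\epsilon_2$ is so small that $C'\epsilon_2\le\epsilon_1$ and $\sum_j(C'\epsilon_2\vartheta^{3j/4})^\gamma\le\tau/4$. We obtain planes $P^j$ with
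\[
H(\vartheta^j,P^j)\le C\epsilon^2\vartheta^{3j/2},\qquad|\vec P^j-P_0|\le C\epsilon,\qquad\mu^\Upsilon(\cB_{16\vartheta^j})\le C\vartheta^{jn}.
\]
At each radius we apply Lemma \ref{lem height}, after a rigid motion as in the proof of Proposition \ref{prop decay}. It shows that $|y_{P^j}|\le\vartheta^j$ on the support in $\cB_{\vartheta^j}$, and it bounds the tilt there.

Each $\Upsilon(P^j)$ is the graph $\Gamma(Q)$ of a quadratic polynomial; write $T_Q$ for the direction of such a graph. We return to the original coordinates by means of \eqref{compare}. For all $q\in K$ and $r\le1/4$ we get $\mu(\cB_r(q))\le Cr^n$, and a quadratic polynomial $Q=Q_{q,r}$ with $|D^2Q|\le C\epsilon$ and
\begin{equation}\label{campanato}
\int_{\cB_r(q)}\Big(\frac{|z-Q|^2}{r^4}+\frac{|y-DQ|^2}{r^2}+|T-T_Q|^2\Big)dV\le C\epsilon^2r^{n+3/2}.
\end{equation}
For $r\ge1/128$ we take $Q=0$, which is allowed by Lemma \ref{lem height}.

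\emph{Step 2: the graph.} Suppose that two such polynomials $Q,Q'$ satisfy \eqref{campanato} on the same ball. By \eqref{lower}, there is a pair $(p,T)$ over this ball at which both integrands are at most $C\epsilon^2r^{3/2}$. Hence
\begin{equation}\label{poly}
|D^i(Q-Q')|\le C\epsilon r^{11/4-i}\quad\text{on }B_r(x(q)),\qquad i=0,1,2.
\end{equation}
Apply this to consecutive dyadic radii. It follows that $Q_{q,r}$ converges as $r\to0$ to a polynomial $Q_q$ with $\|Q_q\|_{C^2(B_1)}\le C\epsilon$, and that \eqref{campanato} holds with $Q=Q_q$ for all $r\le1/4$. In particular $q\in\Gamma(Q_q)$.

Let $q,q'\in K$ lie over $x,x'$, and put $d=d(q,q')$. If $d\le1/8$, we use \eqref{poly} on $\cB_d(q')\subset\cB_{2d}(q)$. Otherwise we use the $C^2$ bounds. In both cases
\[
|D^i(Q_q-Q_{q'})(x')|\le C\epsilon d^{11/4-i},\qquad i=0,1,2.
\]
Thus $q^{-1}q'=(x'-x,\,O(\epsilon d),\,O(\epsilon d^2))$, which forces $d\le2|x-x'|$ when $\epsilon_2$ is small. So $K$ projects injectively to $\R^n$, and the $Q_q$ satisfy the hypotheses of Whitney's extension theorem \cite[Chapter VI, Theorem 4]{St}. We obtain $u$ with $\|u\|_{C^{2,3/4}(\R^n)}\le C\epsilon$ whose Taylor polynomial at $x(q)$ is $Q_q$ for all $q\in K$. In particular $K\subset\Gamma(u)$.

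Cover $K$ by $O(r^{-n})$ balls $\cB_r(q)$ and sum \eqref{campanato}. This gives
\[
\int_K|T-T_p\Gamma(u)|^2\,dV(p,T)\le Cr^{3/2}
\]
for all small $r$, so the integral vanishes. Since $\cC_{1/6}\subset\cB_{1/2}$, Lemma \ref{lem graph} now gives the conclusion.

\emph{Step 3: the value of $m_*$.} Suppose that $m_*<1$. Then $V_k\to m|P_0|$ near $0$ for some sequence as in subsection \ref{subsec conv} and some $0<m<\min\{1,2m_*\}$. After small left translations and a fixed dilation, Steps 1 and 2 apply to $V_k$ with $\epsilon\to0$. So near $0$ we have $V_k=\theta_k|\Gamma(u_k)|$ with $u_k\to0$ in $C^2$, and hence $\theta_k\to m$. But $\theta_k\ge1$ by the definition of $\cV_\kappa$, a contradiction. Therefore $m_*=1$, and Steps 1 and 2 prove the theorem as stated.
\end{proof}

\section{Proof of Theorem \ref{thm general}}\label{sec general}

We first record what rectifiability says about blow-ups. Let $V$ be any rectifiable Hamiltonian stationary Legendrian varifold. Almost every $q$ has an approximate tangent plane with multiplicity $\theta(q)$, and is a Lebesgue point of the tangent plane map \cite{Si}. Use adapted frames at $q$ with a fixed matrix that sends $P_0$ to this plane. The ball $\cB_r$ lies in the Euclidean ball of radius $r(1+r^2)^{1/2}$. So the pull-backs have locally bounded masses, and every limit $V_\infty$ satisfies
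\begin{equation}\label{ae blowup}
T=P_0\ \text{ and }\ y=0\ \text{ a.e.},\qquad\mu_\infty(\cB_r)\le\theta(q)\omega_nr^n\ \text{ for all }r>0.
\end{equation}
In particular, $V_\infty$ satisfies \eqref{invariance}.

\begin{proof}[Proof of Theorem \ref{thm general}]
Locally $(V,h)\in\cV_\kappa$ for some $\kappa>0$. Statement (i) follows from \eqref{metric decay} and Theorem \ref{thm eps}.

At a point where \eqref{ae blowup} holds, Lemma \ref{lem leaves} shows that $V_\infty=m|P_0|$ near $0$, with $m\le\theta(q)$. If $\theta(q)<2$, then Theorem \ref{thm eps} applies to the pull-backs in a small ball around $0$. This proves (ii).

The regular set is open by definition. Let $U$ be an open set that meets $\spt V$, and let $\theta_0\ge1$ be the essential infimum of $\theta$ in $U$. Then $V/\theta_0$ satisfies the hypotheses in $U$, and has multiplicity less than $2$ on a set of positive measure. By (ii), $U$ contains a regular point. This proves (iii).

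Now let $n\ge3$, $M=\mathbb H$ and $h=I$. The following example uses the failure of monotonicity found in \cite[Appendix B]{Or}. The product torus of radius $\rho$ has the properly embedded Legendrian lift
\[
L_\rho=\big\{\zeta=(\rho e^{i\beta_1},\dots,\rho e^{i\beta_n}),\ t=\rho^2(\beta_1+\dots+\beta_n)\ :\ \beta\in\R^n\big\}.
\]
If $\vec H$ is the mean curvature vector of the torus, then $J\vec H$ is a parallel tangent field. So $\int_{L_\rho}\cD f=\int_{L_\rho}J\vec H\cdot\nabla f=0$, and $L_\rho$ is Hamiltonian stationary. Every left translate of $L_\rho$ is periodic in $t$, with period $2\pi\rho^2$ and volume $(2\pi\rho)^n$ per period. Its volume in $\cB_r$ is thus at most $C\rho^{n-2}r^2$ for $r\ge\rho$.

Take a dense sequence $p_j\in\mathbb H$ with $\zeta(p_j)\ne0$, and let $L^j$ be a left translate of $L_{\rho_j}$ through $p_j$. Since $n\ge3$, we can choose distinct $\rho_j$ so small that $L^j$ misses $\cB_{|\zeta(p_j)|/2}$ and has volume at most $2^{-j}r^{n+1}$ in every $\cB_r$. Then
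\[
V=|P_0|+\sum_j|L^j|
\]
is a rectifiable Hamiltonian stationary varifold. It has $\theta=1$ almost everywhere, because distinct connected closed analytic submanifolds meet in null sets. Its blow-up at $0$ is a plane of multiplicity one. But $\spt V=\mathbb H$, so $V$ has no regular point.
\end{proof}

\section{Proof of Theorem \ref{thm surfaces} and Corollary \ref{cor lag}}\label{sec surfaces}

In this section $n=2$. We need the monotonicity formula of \cite{R} and \cite{PR} for a general compatible metric, so we include a derivation. The test function is theirs.

Put $s=|\zeta|^2/2$ and $w=s+it$. On $\mathbb H\setminus\{0\}$ define the smooth functions
\[
\sigma=\log(2|w|)=2\log\|p\|,\qquad\phi=\arg w\in[-\pi/2,\pi/2].
\]
We have $\nabla s=\zeta$ and $\nabla t=J\zeta$. Write $\nabla^T=T\nabla$. Since $T$ is Lagrangian, $|\nabla^Ts|^2+|\nabla^Tt|^2=2s$. Therefore
\begin{equation}\label{grad phi}
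|\nabla^T\sigma|^2+|\nabla^T\phi|^2=\frac{2\cos\phi}{|w|},\qquad\nabla\phi=\frac{sJ\zeta-t\zeta}{|w|^2}.
\end{equation}
For $f=f(s,t)$ we have $J\nabla f=f_sJ\zeta-f_t\zeta$. With $G=f_s-if_t$ and the complex bilinear dot product, this gives
\[
\cD f=\operatorname{Im}\big(2G+\nabla^TG\cdot\nabla^Tw\big).
\]

Fix a smooth $\chi$ that equals $1$ on $(-\infty,-\log4]$, vanishes on $[0,\infty)$, and has $\chi'<0$ in between. Let $\chi_r=\chi(\sigma-2\log r)$, with primes denoting derivatives in $\sigma$. For $f=\phi\chi_r$ we have $G=(\phi\chi_r'-i\chi_r)/w$. Using \eqref{grad phi} we find
\begin{equation}\label{pointwise}
\cD(\phi\chi_r)=K_r-2\chi_r|\nabla^T\phi|^2,
\end{equation}
where
\[
K_r=-\frac{2\chi_r'}{|w|}(\cos\phi+\phi\sin\phi)+2\chi_r'|\nabla^T\phi|^2+(\chi_r''-2\chi_r')\,\phi\,\nabla^T\sigma\cdot\nabla^T\phi.
\]
The function $K_r$ is continuous, invariant under $U(2)$, bounded by $Cr^{-2}$, and zero outside $\cB_r\setminus\cB_{r/2}$. We have $\cos\phi+\phi\sin\phi\ge1$. Also $(\chi'')^2\le C|\chi'|$, because $\chi'$ has one sign. So \eqref{grad phi} and Young's inequality give
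\begin{equation}\label{coercive}
K_r\ge|\chi_r'|/|w|-C|\nabla^T\phi|^2.
\end{equation}

Define
\[
\Phi(r)=\frac1{4\pi}\int K_r\,dV.
\]
For $V=m|P_0|$ this equals $m$. We write $\Phi(q,r)$ for the value of $\Phi(1)$ for the pull-back by an adapted frame with center $q$ and radius $r$. It is continuous in $q$. The \emph{density} is
\[
\Theta_V(q)=\lim_{r\to0}\Phi(q,r).
\]
We show below that for rectifiable $V$ the mass ratios are locally bounded and this limit exists everywhere. It does not depend on the Darboux chart, since the rescaled transition maps converge smoothly to a unitary map.

\begin{prop}\label{prop mono}
There are absolute constants $\lambda_0,C>0$ with the following property. Let $V$ be Hamiltonian stationary in $\cB_2$, with $h(0)=I$ and $\lambda=[h]_{\cB_2}\le\lambda_0$. Assume that $\Lambda=\sup_{r\le1}r^{-2}\mu(\cB_r)$ is finite. Then $\Theta=\lim_{r\to0}\Phi(r)$ exists, $0\le\Theta\le C\Lambda$, and
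\begin{gather}
\Big|\Phi(r)-\Theta-\frac1{2\pi}\int\chi_r|\nabla^T\phi|^2\,dV\Big|\le C\lambda\Lambda r\qquad(r\le1),\label{mono}\\
\sup_{r\le1/4}r^{-2}\mu(\cB_r)\le C\big(|\Phi(1)|+\lambda\Lambda\big),\qquad\Lambda\le C\mu(\cB_1).\label{upper}
\end{gather}
\end{prop}

\begin{proof}
For $r/2\le r'\le r\le1$, test with $\phi(\chi_r-\chi_{r'})$. By \eqref{pointwise}, and by \eqref{metric error} and \eqref{metric decay} at radius $r$,
\begin{equation}\label{annulus}
\Big|\Phi(r)-\Phi(r')-\frac1{2\pi}\int(\chi_r-\chi_{r'})|\nabla^T\phi|^2\,dV\Big|\le C\lambda\Lambda r.
\end{equation}
Summing over dyadic radii extends this to all $r'\le r$. Since $|\Phi|\le C\Lambda$, the integral of $\chi_1|\nabla^T\phi|^2$ is finite. Hence the limit $\Theta$ exists and \eqref{mono} holds. Integrating \eqref{coercive} over $\cB_r$ and letting $r\to0$ gives $\Theta\ge0$.

Put $A=|\Phi(1)|+\lambda\Lambda$. For $r\le1/2$, estimate \eqref{mono} bounds both $\Phi(r)$ and $\int_{\cB_r}|\nabla^T\phi|^2dV$ by $CA$. Then \eqref{coercive} gives
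\[
\mu(\{0.6\,r\le\|p\|\le0.9\,r\})\le CAr^2.
\]
Summing over the radii $(2/3)^jr$ proves the first inequality in \eqref{upper}. It implies $\Lambda\le C\mu(\cB_1)+C\lambda\Lambda$, and the last term can be absorbed if $\lambda_0$ is small.
\end{proof}

\begin{lem}\label{lem noncollapse}
There are absolute constants $\lambda_1,\kappa_0>0$ with the following property. Let $V$ be rectifiable and Hamiltonian stationary in $\cB_1$, with $[h]_{\cB_1}\le\lambda_1$. Then the ratios $r^{-2}\mu(\sB_r(q))$ are locally uniformly bounded, and $\Theta_V$ exists everywhere. At almost every $q$, the pull-backs used in \eqref{ae blowup} converge to $\Theta_V(q)|P_0|$. If $\Theta_V\ge1$ almost everywhere, then $(V,h)\in\cV_{\kappa_0}(\cB_1)$.
\end{lem}

\begin{proof}
Call $q\in\spt V$ generic if it has the properties listed before \eqref{ae blowup}. At such a point the mass ratios are bounded, so Proposition \ref{prop mono} applies in adapted frames. The resulting bound \eqref{upper} is locally uniform, and generic points are dense in $\spt V$. Hence the mass ratios are locally uniformly bounded at all points, and the proposition applies everywhere.

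Let $V_\infty$ be a limit as in \eqref{ae blowup}. The integral of $|\nabla^T\phi|^2$ over $\cB_r$ is scale invariant and tends to zero with $r$. So $\nabla^T\phi=0$ almost everywhere for $V_\infty$. Since $T=P_0$ and $y=0$, formula \eqref{grad phi} gives $zx=0$ on $\spt V_\infty$. By \eqref{invariance}, $\mu_\infty$ is invariant under translations in $x$. Therefore $V_\infty=m|P_0|$, and $\Theta_V(q)=m\le\theta(q)$.

Suppose that $\Theta_V\ge1$ almost everywhere. Then also $\theta\ge1$ almost everywhere. If $\Theta_V(q)\ge1$ and $\sB_r(q)\subset\cB_1$, then Proposition \ref{prop mono} at radius $r/2$ gives $1\le Cr^{-2}\mu(\sB_r(q))$. Such points are dense in $\spt V$, so the bound holds on all of $\spt V$ with a larger constant.
\end{proof}

Part (i) of Theorem \ref{thm surfaces} will follow by rescaling at a radius where flatness is lost, in the spirit of \cite{W} and \cite[Section 4]{CM}. The limit is identified by the next lemma.

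\begin{lem}\label{lem rigidity}
Let $V$ be Hamiltonian stationary in $(\mathbb H,I)$, with $\Phi(q,r)=1$ for all $q\in\spt V$ and $r>0$. If $V$ has a regular point, then $\spt V$ lies in a Legendrian plane.
\end{lem}

\begin{proof}
By \eqref{pointwise}, formula \eqref{annulus} holds with zero error around every $q\in\spt V$. So the gradient of $p\mapsto\phi(q^{-1}p)$ along $\spt V$ vanishes at every regular point $p\ne q$. Move a regular point to $0$ and its tangent plane to $P_0$ by a rigid motion. In the coordinates $(\zeta,t)$ we have $q^{-1}=-q$, so \eqref{grad phi} gives
\begin{equation}\label{rigid}
sy=tx\quad\text{on all of }\spt V.
\end{equation}
Near $0$ the support is $\Gamma(u)$, where $u=u_3+O(|x|^4)$ and $u_3$ is a homogeneous cubic. On this graph $t=x\cdot Du-2u=u_3+O(|x|^4)$. The leading terms in \eqref{rigid} are $\frac12|x|^2Du_3=u_3x$. Taking the inner product with $x$ gives $\frac32u_3=u_3$, so $u_3=0$.

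Thus the tangent plane has vanishing derivative at every regular point. So the support agrees with $P_0$ near $0$, and we may apply \eqref{rigid} with $(a,0,0)$ as the origin for all small $a\in\R^2$. For every $(x,y,z)\in\spt V$ we get
\[
\tfrac12\big(|x-a|^2+|y|^2\big)\,y=\big((x-a)\cdot y-2z\big)(x-a).
\]
If $y\ne0$, then $x-a$ is parallel to $y$ for an open set of $a$, which is impossible. So $y=0$, and then $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm surfaces}]
By \eqref{metric decay}, Lemma \ref{lem noncollapse} applies near every point. So (ii) and (iii) follow from parts (i) and (iii) of Theorem \ref{thm general}.

To prove (i), take $\kappa=\kappa_0$ and $\tau=1/2$ in Theorem \ref{thm eps}. Call $(q,r)$ \emph{flat} if the pull-back by some adapted frame with center $q$ and radius $r$ satisfies the hypotheses of that theorem with $\epsilon=\epsilon_2$.

Suppose that (i) fails. Then there are varifolds $V_k$ with singular points $p_k\in\spt V_k$ such that $\Theta_{V_k}(p_k)<1+1/k$. We work in charts as in Lemma \ref{lem noncollapse}. Let $\Lambda_k\ge1$ bound the mass ratios near $p_k$. Choose a small $\rho_k\le1/(k\Lambda_k)$ with $\Phi_k(p_k,\rho_k)<1+1/k$. By continuity this inequality persists for centers in a small neighborhood $U_k$ of $p_k$. By \eqref{mono} and \eqref{metric decay},
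\begin{equation}\label{pinched}
|\Phi_k(q,r)-1|\le C/k\quad\text{for }q\in U_k\cap\spt V_k,\ r\le\rho_k.
\end{equation}
Here the lower bound holds first where $\Theta_{V_k}\ge1$, and then on $U_k\cap\spt V_k$ by continuity.

Let $k$ be large. By Lemma \ref{lem noncollapse}, there are points $q_k\in\spt V_k$ arbitrarily close to $p_k$ at which the pull-backs converge to a plane. Its multiplicity is less than $3/2$ by \eqref{pinched}. So $(q_k,r)$ is flat for all small $r$. It is not flat for $r=13\,d(q_k,p_k)$, since otherwise $p_k$ would be regular. Hence there is $r_k\le13\,d(q_k,p_k)$ such that
\[
(q_k,r_k)\text{ is flat},\qquad(q_k,2r_k)\text{ is not flat}.
\]
By taking $q_k$ close enough to $p_k$, we arrange that $4kr_k\le\rho_k$ and $\sB_{kr_k}(q_k)\subset U_k$.

Pull back $V_k$ by a frame that shows $(q_k,r_k)$ to be flat. By \eqref{upper} at radius $\rho_k$, the masses are locally bounded. A subsequence converges to a varifold $V_\infty$ that is Hamiltonian stationary in $(\mathbb H,I)$. By \eqref{pinched} it has $\Phi(q,r)=1$ for all $q\in\spt V_\infty$ and $r>0$. The graphs given by Theorem \ref{thm eps} subconverge in $C^2$, with the same $C^{2,3/4}$ bound. So $0$ is a regular point of $V_\infty$ by Lemma \ref{lem graph}.

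By Lemma \ref{lem rigidity}, after a fixed unitary change of the frames, $\spt V_\infty\subset P_0$. Lemma \ref{lem height} gives $V_\infty=m|P_0|$, and $m=\Phi(0,1)=1$. But then $(q_k,2r_k)$ is flat for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor lag}]
After an affine symplectic change of coordinates, $p=0$, $h(0)=I$ and $T_pL=\{y=0\}$. Extend $h$ to be independent of $z$. By exactness, each $L_k$ lifts to a properly immersed Legendrian surface. The mean curvature form of $L_k$ is co-closed \cite[Proposition 2.3]{CM}, so the lift is Hamiltonian stationary. Its density is at least $1$, and Lemma \ref{lem noncollapse} applies near the $z$-axis, uniformly in $z$.

Fix $\delta>0$. We claim that there are arbitrarily small $r>0$ such that, for all large $k$, the part of $r^{-1}L_k$ in $B_{1/10}\times B_{1/10}$ is a single graph $y=Du_k(x)$ with $\|u_k\|_{C^{2,3/4}}\le\delta$. If not, there are $r_j\to0$ and $k_j\to\infty$ for which this fails, and such that $r_j^{-1}L_{k_j}$ converges to the plane $\{y=0\}$ with multiplicity one.

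Apply left translations, with $\zeta$-components tending to zero, so that the lifts pass through $0$. A subsequence converges to a varifold $V_\infty$ with $y=0$ and $T=P_0$. By \eqref{invariance}, Lemma \ref{lem leaves} and $m_*=1$, we have $V_\infty\ge|P_0|$. This accounts for all the mass of the projections. So $V_\infty=|P_0|$, and over compact subsets of $\R^4$ no mass escapes to $z=\pm\infty$. By \eqref{lower}, the entire lifts over such sets approach $P_0$. Theorem \ref{thm eps} applies with $\epsilon\to0$ and gives a contradiction, which proves the claim.

For small $\delta$ and $r$, Lemma \ref{lem graph} bounds all derivatives of $u_k$ on $B_{1/20}$. Hence the convergence near $p$ is smooth.
\end{proof}

\end{document}
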